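\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}

\begin{document}

\title{Failure of the Global Euler Limit for the Boltzmann Equation\\ and the Vlasov-Poisson-Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
As the Knudsen number $\eps$ tends to zero, the hard-sphere system
\begin{equation}\label{vpb}
\dt F^\eps+v_1\partial_xF^\eps+\sigma E^\eps\partial_{v_1}F^\eps=\frac1\eps Q(F^\eps,F^\eps),
\qquad \partial_xE^\eps=\int_{\R^3}F^\eps dv-\bar\rho,
\end{equation}
formally reduces to the Euler-Poisson system
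\begin{equation}\label{ep}
\begin{gathered}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=\sigma\rho E,\qquad E_x=\rho-\bar\rho,\\
e_t+((e+p)u)_x=\sigma\rho uE,\qquad p=\rho\theta,\qquad e=\tfrac12\rho u^2+\tfrac32p .
\end{gathered}
\end{equation}
We prove that this limit is false in general for data of finite mass, energy and entropy, both for an electron gas ($\sigma=1$) and for the Boltzmann equation ($\sigma=0$). We construct periodic strong solutions of \eqref{vpb} whose initial data converge strongly, together with their energy and entropy. The solutions converge strongly to a local Maxwellian, and their entropy production tends to zero. Yet the limit violates the local conservation of energy: at a positive time, all but an arbitrarily small part of the energy crosses a vacuum instantaneously.
\end{abstract}

\numberwithin{equation}{section}

\section{Introduction and Formulation}

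In \eqref{vpb}, $F^\eps(t,x,v)\ge0$ is a density of particles with position $x\in\T=\R/4\mathbb Z$ and velocity $v\in\R^3$. It is a solution of the three dimensional problem that depends on one space variable. The field has mean zero, and $\bar\rho>0$ is a constant neutralizing background. The collision operator is
\[
Q(G_1,G_2)=\int_{\R^3\times S^2}|(v-v_*)\cdot\xi|\,\{G_1(v')G_2(v_*')-G_1(v)G_2(v_*)\}\,dv_*d\xi ,
\]
with $v'=v-[(v-v_*)\cdot\xi]\xi$ and $v_*'=v_*+[(v-v_*)\cdot\xi]\xi$. Its gain part is denoted by $Q^+$. For small $\eps$ one expects $F^\eps$ to be close to a local Maxwellian
\begin{equation}\label{LM}
\omega=\frac{\rho}{(2\pi\theta)^{3/2}}\exp\Big\{-\frac{|v-(u,0,0)|^2}{2\theta}\Big\},
\end{equation}
where $\omega=0$ if $\rho=0$. Inserting \eqref{LM} into the local conservation laws of \eqref{vpb} gives \eqref{ep}.

Guo and Jang \cite{GJ} justified this passage for the small smooth irrotational flows of \cite{G98}, on time intervals that exhaust $[0,\infty)$ as $\eps\to0$. Behind their theorem lies a general question: do the Euler equations describe the limit for all time, without smallness or smoothness? The natural data are those of DiPerna and Lions \cite{DL}, with finite mass, energy and entropy. In the incompressible Navier-Stokes scaling, the corresponding question has a positive answer \cite{GSR}. In the compressible scaling, the formal theorem of Bardos, Golse and Levermore \cite{BGL} assumes convergence of the energy flux $\frac12\int v|v|^2F^\eps dv$, which the physical bounds do not control. This problem of large velocities is a well-known obstacle, see \cite{SR}. We show that it cannot be removed.

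By a \emph{strong solution} we mean a solution such that $F$ and $\nabla_{x,v}F$ are bounded in time with values in $L^2(e^{c|v|^2}dxdv)$ for some $c>0$. Such solutions satisfy all the local conservation laws.

\begin{theorem}\label{main}
Let $\sigma\in[-1,1]$ and $0<\delta<\frac14$. There exist $\bar\rho>0$, times $0<T<T_1<1$, a local Maxwellian $\omega$, and for every small $\eps>0$ a strong solution $F^\eps\ge0$ of \eqref{vpb} on $[0,1]$, with the following properties.

\emph{(i)} We have $\iint(1+|v|^2+|\log\omega(0)|)\,\omega(0)\,dxdv<\infty$, and
\[
\lim_{\eps\to0}\iint(1+|v|^2)\,|F^\eps(0)-\omega(0)|\,dxdv=0 .
\]

\emph{(ii)} We have $\frac12\iint|v|^2F^\eps(t)\,dxdv\le1+\delta$, the entropy $\iint\omega\log\omega\,dxdv$ is constant in time, and
\[
\lim_{\eps\to0}\ \sup_{0\le t\le1}\iint\big\{|F^\eps-\omega|+|F^\eps\log F^\eps-\omega\log\omega|\big\}dxdv=0 .
\]

\emph{(iii)} For $t<T$, $\omega$ vanishes on $\delta\le|x|\le2-\delta$. The energy density $e=\frac12\int|v|^2\omega\,dv$ satisfies
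\begin{equation}\label{jump}
\int_{|x|<\delta}e\,dx\ge1-\delta\quad(0\le t<T),\qquad
\int_{|x-2|<\delta}e\,dx\ge1-\delta\quad(T<t<T_1).
\end{equation}
Consequently, there are no locally integrable functions $q,s$ with $e_t+q_x=s$. In particular, $(\rho,u,\theta)$ is not a weak solution of \eqref{ep}.
\end{theorem}

\begin{remark}
By \emph{(ii)} and Fatou's lemma, the limit of the local energy of $F^\eps$ also jumps at $T$. Hence adding a concentration defect to $e$ does not restore the energy equation. The proof also shows that $\omega$ is a strong $L^1$ limit of smooth solutions of \eqref{ep} itself.
\end{remark}

\begin{remark}
The velocity and the pressure of $\omega(0)$ are bounded, but its density and temperature are unbounded near the edge of the vacuum. Also, $F^\eps(0)$ depends on $\eps$, as it does in \cite{C,GJ,GSR}. The theorem does not decide the question for bounded data, or for a datum independent of $\eps$.
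\end{remark}

The known results on the compressible limit are positive. Smooth Euler flows were treated by Nishida \cite{N}, Caflisch \cite{C} and Guo, Jang and Jiang \cite{GJJ}. The long time expansion of \cite{GJ} has been extended to other plasma models in \cite{GX,LLXZ,LW,YZW}. One dimensional flows with small discontinuities are obtained in \cite{Yu,HWWY,CKK,GD}. For general data, limits of approximate solutions of the Euler system are studied as measure-valued solutions \cite{BF}, a notion that keeps only the total energy balance. M\'acha and Wiedemann \cite{MW} found a measure-valued solution with atomic data that no sequence of weak solutions generates. To our knowledge, Theorem \ref{main} is the first example in which solutions of the Boltzmann equation with strongly convergent data have a hydrodynamic limit that does not solve the Euler equations.

The construction is a Newton's cradle made of gas. Thin cold layers act as rigid \emph{slabs}, and hot light layers between them act as \emph{springs}. The masses of the slabs decrease to zero so slowly that each collision passes on nearly all the energy. Thus the energy reaches an arbitrarily light slab, which crosses the vacuum in an arbitrarily short time. On the other side, a second chain hands it back to heavy slabs. The efficiency of graded collisions goes back to Huygens, and the loss of energy in infinite chains of point masses is discussed by Atkinson \cite{A}. Zababakhin \cite{Z} proposed alternating heavy and light layers as a way to amplify shocks. That variable entropy can instead inhibit shocks is seen in \cite{TY,KR}.

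The main difficulty is to keep the gas free of shocks. To have a limiting datum, each layer must be fixed once and for all, with finite total entropy. It must then withstand the signals from all the lighter layers, however many there are. We use the fact that each slab integrates a signal twice in time, so that a stretch of the chain shields the heavier layers from the lighter ones. This leads to a bootstrap in which the number of controlled time derivatives grows along the chain. The estimates are in the spirit of the bounded derivative method of Kreiss \cite{K}. They close because of the bound \eqref{var} below, which holds whatever collisions take place.

Section 2 defines the layered flows. Section 3 proves that they stay smooth, with local bounds independent of the number of layers. Section 4 follows the energy along the chain. Section 5 realizes each smooth flow by a Hilbert expansion, with no restriction on the variation of the temperature. Section 6 proves Theorem \ref{main}.

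\section{Layered Euler-Poisson Flows}

Let $y$ be a Lagrangian label, and let $a(y),b(y)>0$. Given a motion $x(t,y)$ with $x_y>0$, put
\begin{equation}\label{lag}
u=x_t,\qquad \rho=a/x_y,\qquad x_y=b\,p^{-3/5},\qquad\theta=p/\rho .
\end{equation}
Then mass is conserved, and $\rho\theta^{-3/2}=(a/b)^{5/2}$ is constant along particle paths. For smooth flows, \eqref{ep} therefore reduces to $au_t+p_y=\sigma aE$.

Fix a large integer $n_0$. For $N\ge n_0+2$ let $I=2(N-n_0)$. To each index $0\le i\le I+1$ we assign the \emph{level} $n_i=n_0+\min(i,I+1-i)$, which rises to $N$ and falls again. Set
\begin{equation}\label{par}
\begin{gathered}
m_i=\exp(-n_i^{1/4}),\qquad \bar p_i=m_i^{7/6},\qquad k_i=\lfloor n_i^{1/10}\rfloor,\\
K_i=\exp(m_i^{-9/10}),\qquad \eta_i=\exp(-m_i^{-19/20}).
\end{gathered}
\end{equation}
In Sections 2--4, $C$ and $c$ are positive absolute constants, and $o(1)$ tends to zero as $n_0\to\infty$, uniformly in all other parameters. We often use
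\begin{equation}\label{slow}
m_{i+1}/m_i=1+O(n_i^{-3/4}),\qquad \sum_in_i^Cm_i^c=o(1),\qquad n_i^C(Ck_i)^{Ck_i}\le m_i^{-c}.
\end{equation}
Moreover, $m_{i'}=(1+o(1))m_i$ and $k_{i'}\ge k_i-1$ when $|i'-i|\le k_i+2$.

Let $\chi\ge0$ be smooth, even and supported in $(-\frac14,\frac14)$, with $\int\chi=1$, and let $H(y)=\int_{-\infty}^y\chi$. On the cell $J_i=[i-1,i]$ put $\eta(y)=\eta_{i-1}+(\eta_i-\eta_{i-1})H(y-i+\frac12)$. For $0\le y\le I+1$ define
\begin{equation}\label{ab}
\begin{gathered}
a=\eta+\sum_{i=1}^Im_i\chi(y-i),\qquad b=\eta+\sum_{i=1}^{I+1}b_i\chi(y-i+\tfrac12),\qquad b_i=\ell_i\bar p_i^{\,3/5},\\
\bar p(y)=\bar p_1+\sum_{i=1}^I(\bar p_{i+1}-\bar p_i)H(y-i).
\end{gathered}
\end{equation}
Here $\ell_i=n_i^{-2}$, except at the middle index $i_*=I/2+1$. There we choose $\ell_{i_*}=2-o(1)$ so that $\int b\bar p^{-3/5}dy=2$. The interval $|y-i|\le\frac14$ is \emph{slab} $i$, and $|y-i+\frac12|\le\frac14$ is \emph{spring} $i$. The spring $i_*$ will become the vacuum. Put $\bar\rho_N=\frac12\int a\,dy=o(1)$.

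To obtain well prepared data at $t=0$, we start from rest at $t=-1$ and apply a force for $t<0$ only. Fix a nonincreasing function $\zeta$ with $\zeta=1$ for $t\le-\frac34$, $\zeta=0$ for $t\ge-\frac14$, and $|\zeta^{(j)}|\le C^{j+1}(j!)^2$. Let $g(t)=-m_1^{-3/2}\zeta'(t/m_1)$. Then $g\ge0$ is supported in $(-m_1,0)$ and $\int g=m_1^{-1/2}$. We solve \eqref{lag} together with
\begin{equation}\label{sys}
\begin{gathered}
au_t+p_y=f:=\sigma(1-\zeta)aE+\zeta\bar p_y+g\,m_1\chi(y-1),\qquad E=\int_0^ya-\bar\rho_Nx,\\
x(t,0)=0,\qquad x(t,I+1)=2,\qquad (u,p)|_{t=-1}=(0,\bar p).
\end{gathered}
\end{equation}
The coefficients $a,b,\bar p$ are constant near the two walls. After reflection in the walls, this is a smooth symmetric hyperbolic system for $(u,p,x)$ on a circle. Its solution is static for $t\le-\frac34$. It continues smoothly as long as $p^{-1}$, $p$, $u$, $p_t$ and $u_t$ are bounded, since the equations then bound $p_y$ and $u_y$. For $t\ge0$ it is a solution of \eqref{ep} on $\T$ with background $\bar\rho_N$.

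We describe the chain by
\[
X_i=x(t,i),\quad V_i=X_i',\quad L_i=X_i-X_{i-1},\quad P_i=(b_i/L_i)^{5/3},\quad U_i=\tfrac32P_iL_i,\quad \mu_i=\int_0^ia\,dy .
\]
Thus $L_i$ is the length of spring $i$, while $P_i$ and $U_i$ will approximate its pressure and its energy.

\section{Uniform Estimates for the Layered Flows}

The goal of this section is the absence of shocks.

\begin{prop}\label{smooth}
If $n_0$ is large, then for every $N$ the solution of \eqref{sys} is smooth on $[-1,2]$. For each $i$ we have $p\ge m_i^{3/2}$ on $J_i$, and
\begin{equation}\label{unif}
|\dt^jp|+|\dt^ju|\le\tfrac12K_i\qquad(0\le j\le k_i)
\end{equation}
on $J_i$ and on all the cells between $J_i$ and the nearer wall.
\end{prop}

We argue by continuity. Assume that on some interval $[-1,t_*]\subset[-1,2]$,
\begin{equation}\label{boot}
p\ge K_i^{-1},\qquad|\dt^jp|+|\dt^ju|\le K_i\quad(0\le j\le k_i)\qquad\text{on }J_i,\text{ for all }i.
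\end{equation}
At the index $i$, we write $A\simeq B$ if $A-B$ and its time derivatives of order at most $k_i-3$ are bounded by $K_i^{-1}$. Three lemmas are needed.

\begin{lemma}\label{chain}
Assume \eqref{boot}. On $J_i$ we have
\begin{equation}\label{xprof}
x\simeq X_{i-1}+L_iH(y-i+\tfrac12).
\end{equation}
For $1\le i\le I$ and $|y-i|\le\frac12$, with $H=H(y-i)$,
\begin{equation}\label{pprof}
p\simeq(1-H)P_i+HP_{i+1}-\tfrac12\sigma(1-\zeta)m_i^2H(1-H).
\end{equation}
On the two remaining half cells, $p\simeq P_1$ and $p\simeq P_{I+1}$ respectively. Finally, for $1\le i\le I$,
\begin{equation}\label{ode}
m_iX_i''\simeq P_i-P_{i+1}+\sigma(1-\zeta)m_i(\mu_i-\bar\rho_NX_i)+\zeta(\bar p_{i+1}-\bar p_i)+\mathbf 1_{i=1}m_1g .
\end{equation}
\end{lemma}

\begin{lemma}\label{bounds}
Assume \eqref{boot}. Then
\begin{gather}
\int_0^{I+1}\big\{\tfrac12au^2+\tfrac32px_y\big\}dy\le\tfrac12+o(1),\label{energy}\\
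|V_i|\le2m_i^{-1/2},\qquad m_i^2\le L_i\le2,\qquad m_i^{4/3}\le P_i\le m_i^{-2},\label{size}\\
\int_{-1}^{t_*}\frac{|L_i'|}{L_i}\,dt\le n_i^2\,m_i^{-17/20}.\label{var}
\end{gather}
\end{lemma}

\begin{lemma}\label{sharp}
Assume \eqref{boot}. Then $|\dt^jp|+|\dt^ju|\le\exp(m_i^{-1/10})$ on $J_i$ for $0\le j\le k_i-4$.
\end{lemma}

Lemma \ref{sharp} improves the size in \eqref{boot} but loses four derivatives. We recover them from cells of higher level.

\begin{proof}[Proof of Proposition \ref{smooth}]
It suffices to derive the stated bounds from \eqref{boot}. By \eqref{pprof} and \eqref{size}, $p\ge m_i^{3/2}$ on $J_i$, and
\begin{equation}\label{gam}
|p_t|/p\le C\big(1+|L_i'|/L_i+|L_{i+1}'|/L_{i+1}\big)\qquad\text{for }|y-i|\le\tfrac12 .
\end{equation}
At a wall, the term without meaning is omitted.

Fix $i\le i_*$; the other side is treated in the same way. Let $r$ be the first index with $n_r\ge1.01\,n_i$, and let $r=I+1$ if there is none. We work on $Z=[0,r]$. Every cell $J_{i'}$ meeting $Z$ has $m_{i'}\ge m_i^{1.003}$. Put $k=k_i$ and $A=\exp(m_i^{-6/7})$. Since $1.003\cdot\frac{17}{20}<\frac67$, \eqref{var} and \eqref{gam} give
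\begin{equation}\label{gronw}
\exp\int_{-1}^{t_*}\Gamma\,dt\le A,\qquad\Gamma=\sup_Z|p_t|/p .
\end{equation}
Let $\beta=\frac35p^{-8/5}$, and define
\[
\mathcal E_j^2=\int_Z\big\{a|\dt^ju|^2+b\beta|\dt^jp|^2\big\}dy,\qquad
D_j=A+\max_{l\le j}\sup_t\mathcal E_l+\max_{l\le j-1}\sup_{t,Z}\big(|\dt^lp|+|\dt^lu|\big).
\]
Lemma \ref{sharp} gives $D_3\le A^C$. We claim that
\begin{equation}\label{rec}
D_j\le D_{j-1}^{Ck}\qquad(4\le j\le k+1).
\end{equation}

Differentiating \eqref{sys} and $u_y=b\,\dt(p^{-3/5})$ in time, we get
\[
a\dt^{j+1}u+\dt^jp_y=\dt^jf,\qquad
b\beta\,\dt^{j+1}p+\dt^ju_y=-(j+1)b\beta_t\,\dt^jp+bR_j .
\]
Each term of $R_j$ is a power of $p$ times a product of time derivatives of $p$, whose orders are at most $j-1$ and add up to $j+1$. As $j\ge4$, at most one factor has order $j-1$. We put a factor of highest order in $L^2(b\beta\,dy)$ and the others in $L^\infty$. Also, $\dt^jf$ involves only $\dt^lu$ with $l\le j-1$, and it does so linearly. The combinatorial constants and the derivatives of $\zeta$ and $g$ are at most $A$. Hence
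\[
\|(b/\beta)^{1/2}R_j\|_{L^2(Z)}+\max_{l\le j}\|a^{-1/2}\dt^lf\|_{L^2(Z)}\le D_{j-1}^{Ck}.
\]
The energy identity now yields
\[
\frac d{dt}\mathcal E_j^2\le Ck\Gamma\mathcal E_j^2+D_{j-1}^{Ck}\mathcal E_j+2|\dt^jp\,\dt^ju|(t,r).
\]
If $r=I+1$, the boundary term is zero. Otherwise $k_r-4\ge k+1$, and Lemma \ref{sharp} bounds it by $A$. Since $\mathcal E_j(-1)=0$, we obtain $\mathcal E_j\le D_{j-1}^{Ck}$ from \eqref{gronw}.

Next, $\dt^{j-1}p_y=\dt^{j-1}f-a\dt^ju$ and $\int a\le1$. So the oscillation of $\dt^{j-1}p$ on $Z$ is at most $D_{j-1}^{Ck}$. We also have
\[
\min_Z|\dt^{j-1}p|\le\Big(\int_Zb\beta\,dy\Big)^{-1/2}\mathcal E_{j-1}\le A\mathcal E_{j-1}.
\]
This bounds $\dt^{j-1}p$ pointwise. Finally, $\dt^{j-1}u=\int_0^yb\,\dt^j(p^{-3/5})$. In this integral $\dt^jp$ is controlled by $\mathcal E_j$, and $\dt^{j-1}p$ occurs at most once in each term. This proves \eqref{rec}.

By \eqref{slow} we conclude that
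\[
\log D_{k+1}\le(Ck)^{k}m_i^{-6/7}\le m_i^{-9/10}-\log2,
\]
which gives \eqref{unif} on $Z$.
\end{proof}

\subsection{Reduction to the chain: Proof of Lemma \ref{chain}}

Every error below contains the factor $\eta$, which is at most $\eta_i^{1/2}$ on $J_i\cup J_{i+1}$. By \eqref{boot}, the other factors contribute at most $K_i^{Ck_i}$ after $k_i-3$ time derivatives. This is acceptable, because $\eta_i^{1/2}K_i^{Ck_i}\le K_i^{-1}$ by \eqref{par} and \eqref{slow}.

Outside the slabs, $p_y=\eta\{\sigma(1-\zeta)E-u_t\}\simeq0$. Outside the springs, $x_y=\eta p^{-3/5}\simeq0$. Hence on $J_i$,
\[
x_y\simeq b_i\chi(y-i+\tfrac12)\,p(t,i-\tfrac12)^{-3/5}.
\]
Integration gives \eqref{xprof} and $p(t,i-\frac12)\simeq P_i$.

On slab $i$ we have $u_t\simeq X_i''$ and $E\simeq\mu_i+m_i(H-\frac12)-\bar\rho_NX_i$. So \eqref{sys} reads, for $|y-i|\le\frac12$,
\[
p_y\simeq\big\{c_i(t)+\sigma(1-\zeta)m_i^2(H-\tfrac12)\big\}\chi(y-i),
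\]
where $c_i+m_iX_i''$ is the sum of the last three terms in \eqref{ode}. The primitive of $(H-\frac12)\chi$ is $-\frac12H(1-H)$. Integrating across the slab gives $c_i\simeq P_{i+1}-P_i$, which is \eqref{ode}. Integrating up to $y$ then gives \eqref{pprof}. \qed

\subsection{Total compression: Proof of Lemma \ref{bounds}}

The left side of \eqref{energy} is $o(1)$ at $t=-1$, and its time derivative is $\int fu\,dy$. We have $|E|\le\int a=o(1)$, $\int\bar p_y^2/a\le C\sum m_i^{4/3}$ and $m_1^{1/2}\int g=1$. Therefore
\begin{equation}\label{work}
\int_{-1}^{t_*}\|a^{-1/2}f\|_{L^2}\,dt\le1+o(1),
\end{equation}
and \eqref{energy} follows. By Lemma \ref{chain}, $m_iV_i^2\le2$ and $U_i=\frac32b_i^{5/3}L_i^{-2/3}\le1$. Since $b_i\ge n_i^{-2}m_i^{7/10}$ and $L_i\le2$, this gives \eqref{size}.

Consider the impulse $\Pi(t,y)=\int_{-1}^tp\,ds$. As $\Pi_y=\int_{-1}^tf\,ds-au$, \eqref{energy} and \eqref{work} give $\|a^{-1/2}\Pi_y\|_{L^2}\le C$. In particular, the oscillation of $\Pi$ in $y$ is bounded. Moreover,
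\[
\frac d{dt}\int\Pi x_y\,dy=\int px_y\,dy-\int\Pi_yu\,dy\le C,\qquad\int x_y\,dy=2 .
\]
Hence $\Pi\le C$, and so $\int P_i\,dt\le C$ for all $i$. By \eqref{ode}, $\int|L_i''|\,dt\le C/m_i$. We integrate the identity $(L\log L)''=(1+\log L)L''+(L')^2/L$ and use \eqref{size} to get
\[
\int\frac{(L_i')^2}{L_i}\,dt\le Cn_i^{1/4}m_i^{-1}.
\]
On the other hand,
\[
\int\frac{dt}{L_i}=b_i^{-1}\int P_i^{3/5}dt\le Cn_i^2m_i^{-7/10}.
\]
The Cauchy-Schwarz inequality gives \eqref{var}. \qed

\subsection{Time derivatives: Proof of Lemma \ref{sharp}}

For $1\le j\le k_i-3$, let $B_j$ be $m_i^{-1}$ plus the supremum of $|X_{i'}^{(l)}|$ over $t$, $l\le j$ and $|i'-i|\le k_i-j$. By \eqref{size}, $B_1\le2m_i^{-1}$. Differentiate \eqref{ode} $j-1$ times at the index $i'$. The right side involves only $X_{i'-1}$, $X_{i'}$, $X_{i'+1}$ and their derivatives of order less than $j$. The lengths are bounded below by \eqref{size}, and $g$ occurs only when $m_1$ is comparable to $m_i$. Hence $B_{j+1}\le B_j^{Ck_i}$, and
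\[
\log B_{k_i-3}\le(Ck_i)^{k_i}n_i^{1/4}.
\]
The lemma follows from \eqref{xprof}, \eqref{pprof} and \eqref{slow}. \qed

\section{Transfer of Energy}

Lemmas \ref{chain} and \ref{bounds} now hold on $[-1,2]$. We follow only the front of the disturbance. The motion behind the front may be complicated, but it can only push the front forward.

\begin{prop}\label{transfer}
At $t=0$ we have $L_j=(1+o(1))\ell_j$ for all $j$, and $|V_j|\le1$ for $j\ge2$. There are times $0=t_1<t_2<\dots<t_I=o(1)$ with
\begin{equation}\label{times}
c\,n_i^{-2}m_i^{1/2}\le t_{i+1}-t_i\le Cn_i^2m_i^{1/2},
\end{equation}
such that for $t_i\le t\le t_{i+1}$,
\begin{gather}
\tfrac12m_iV_i^2+U_{i+1}+\tfrac12m_{i+1}V_{i+1}^2\ge\tfrac12-o(1),\label{front}\\
L_{i+1}\le3\ell_{i+1},\qquad X_j(t)=X_j(-1)+o(1)\quad(j\ge i+1).\label{place}
\end{gather}
\end{prop}

\begin{proof}
\textbf{Step 1: the chain ahead of the front.} Call spring $j$ \emph{relaxed} if $\ell_j/2\le L_j\le2\ell_j$. In that case $P_j\le Cm_j^{7/6}$. Suppose that $r\ge2$ and that the springs $j\ge r$ are relaxed on $[-1,t]$. By \eqref{ode},
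\[
X_j''=\sigma(1-\zeta)(\mu_j-\bar\rho_NX_j)+O(m_j^{1/6})=o(1)\qquad(j\ge r).
\]
This also holds at the wall $j=I+1$, where $\mu_j=\bar\rho_NX_j$. Subtracting, we get $|L_j''|\le Cm_j^{1/6}+\bar\rho_NL_j$ for $j\ge r+1$. Therefore, on $[-1,t]$,
\begin{equation}\label{rest}
|V_j|+|X_j-X_j(-1)|=o(1)\quad(j\ge r),\qquad L_j=(1+o(1))\ell_j\quad(j\ge r+1).
\end{equation}
By continuity, all these springs stay relaxed as long as spring $r$ does.

On $[-1,0]$ the same argument applies to the whole chain, since $g$ displaces $X_1$ by at most $m_1^{1/2}$. This proves the assertions at $t=0$, and it gives $V_1(0)=m_1^{-1/2}+o(1)$.

\textbf{Step 2: the induction.} Define
\[
\lambda_i=\frac{m_i}{m_i+m_{i+1}},\qquad w_1=(1-n_1^{-2})m_1^{-1/2},\qquad w_{i+1}=(1-n_i^{-2})\,2\lambda_iw_i .
\]
By \eqref{slow},
\[
\frac{m_{i+1}w_{i+1}^2}{m_iw_i^2}=(1-n_i^{-2})^2\Big\{1-\Big(\frac{m_i-m_{i+1}}{m_i+m_{i+1}}\Big)^2\Big\}=1-O(n_i^{-3/2}).
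\]
The losses are summable, so $m_iw_i^2=1-o(1)$ for all $i$.

Assume that $V_i(t_i)\ge w_i$ and that the springs $j\ge i+1$ are relaxed on $[-1,t_i]$. This is true for $i=1$. Let $[t_i,t_{i+1}]\subset[t_i,2]$ be the maximal interval on which $V_{i+1}\le w_{i+1}$ and spring $i+2$ is relaxed. We estimate on this interval, and we write $m,n,\lambda$ for $m_i,n_i,\lambda_i$ and $L,P,U$ for $L_{i+1},P_{i+1},U_{i+1}$.

\textbf{Step 3: an almost monotone quantity.} Let $\bar m=\lambda m_{i+1}$ be the reduced mass, and put
\[
V=\lambda V_i+(1-\lambda)V_{i+1},\qquad W=\big\{(L')^2+2U/\bar m\big\}^{1/2},\qquad\Phi=V+\lambda W .
\]
Since $V_{i+1}=V+\lambda L'$, the quantity $\Phi$ is the velocity that slab $i+1$ would finally reach if the pair were isolated. From \eqref{ode} and $U'=-PL'$ we get
\[
V'=\lambda P_i/m+O(1),\qquad WW'=L'\{-P_i/m+O(1)\}.
\]
As $P_i\ge0$ and $|L'|\le W$, it follows that $\Phi'\ge-C$, however large $P_i$ is. At time $t_i$ we have $\Phi\ge V-\lambda L'\ge2\lambda w_i-1$. Hence
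\begin{equation}\label{Phi}
\Phi\ge2\lambda w_i-C\ge w_{i+1}+\gamma,\qquad\gamma=\tfrac12n^{-2}m^{-1/2}.
\end{equation}
The left side of \eqref{front} equals $\frac12(m_i+m_{i+1})V^2+\frac12\bar mW^2$. By the Cauchy-Schwarz inequality this is at least $\frac12m_{i+1}\Phi^2$, which proves \eqref{front}.

\textbf{Step 4: duration of the collision.} From \eqref{Phi} and $V_{i+1}\le w_{i+1}$ we get $W-L'\ge\gamma$. So at each time,
\[
\text{either}\quad L'\le-\gamma/4,\qquad\text{or}\quad U\ge\bar m\gamma^2/8\ge cn^{-4}.
\]
In the second case $L\le Cn^6b_{i+1}^{5/2}\le m^{3/2}$, and thus $V_{i+1}'=P/m_{i+1}+O(1)\ge m^{-2}$. We always have $V_{i+1}'\ge-C$ and $|V_{i+1}|\le Cm^{-1/2}$. Hence the second case occupies a total time of at most $Cm^{3/2}$, during which $L$ increases by at most $Cm$. It follows that $L\le3\ell_{i+1}$ and
\begin{equation}\label{left}
t_{i+1}-s\le Cn^2m^{1/2}\{L(s)+m\}\qquad(t_i\le s\le t_{i+1}).
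\end{equation}
Taking $s=t_i$ gives the upper bound in \eqref{times}. In particular, $t_{i+1}=o(1)$.

Until $L$ first falls to $m^{1/20}$, we have $P\le Cm^{13/12}$ and so $|V_{i+1}|\le C$. After that time, \eqref{left} and \eqref{size} show that $X_{i+1}$ moves by at most $Cn^2m^{1/20}$. Therefore $L_{i+2}$ changes by $o(\ell_{i+2})$ on $[t_i,t_{i+1}]$. Since $L_{i+2}(t_i)=(1+o(1))\ell_{i+2}$ by \eqref{rest}, spring $i+2$ stays strictly relaxed. Thus the interval ends with $V_{i+1}(t_{i+1})=w_{i+1}$. This closes the induction and proves \eqref{place}.

Finally, $L$ must fall from at least $\ell_{i+1}/2$ to $m^{1/20}$ before $V_{i+1}$ can reach $w_{i+1}$. As $|L'|\le Cm^{-1/2}$, the lower bound in \eqref{times} follows.
\end{proof}

\section{Hilbert Expansion and Estimates for the Remainder}

In this section we fix a smooth solution of \eqref{ep} on $[0,1]\times\T$ with $\rho,\theta>0$, and $\omega$ is its Maxwellian. Constants may depend on this solution. Let $\omega_M=\exp\{-|v|^2/(8\max\theta)\}$, so that $\sqrt\omega\le C\omega_M$. Write
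\[
\|G\|^2=\iint\frac{G^2}{\omega_M}\,dxdv,\qquad\|G\|_\pm=\|\langle v\rangle^{\pm1/2}G\|,\qquad
\mathcal N(G)^2=\sup_t\|G\|^2+\int_0^1\|G\|_+^2dt .
\]

\begin{prop}\label{hilbert}
For small $\eps$, \eqref{vpb} has a strong solution $F^\eps\ge0$ on $[0,1]$ with $\sup_t\|F^\eps-\omega\|\le C\eps$.
\end{prop}

This is a variant of the theorems in \cite{C,GJ}, and the proof uses the splitting of Caflisch. We give it because we need the field, positivity and large temperature variations at the same time. Let
\[
\mathcal LG=Q(\omega,G)+Q(G,\omega)=-\nu G+\mathcal KG,
\]
where $\nu\sim\langle v\rangle$ and $\int G\,\mathcal LG\,\omega^{-1}dv\le0$. We use three known facts.

\smallskip
(a) The maps $G\mapsto Q^+(\omega_M,G)$, $Q^+(G,\omega_M)$ and $\omega_M\int|v-v_*|G(v_*)dv_*$ are compact on $L^2(dv/\omega_M)$, see \cite{Grad}. They dominate $\mathcal K$, because $\omega\le C\omega_M$. So $\mathcal K$ is bounded on this space, and the norm of $\mathbf 1_{|v|>\Lambda}\mathcal K$ tends to zero as $\Lambda\to\infty$, uniformly in $t,x$.

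(b) With the corresponding norms in $v$ only,
\[
|Q(G_1,G_2)|_-+|Q^+(G_1,G_2)|_-\le C\big(|G_1||G_2|_++|G_1|_+|G_2|\big),
\]
see \cite{G02}. We combine this with $H^1(\T)\subset L^\infty(\T)$.

(c) Let $\frac12<s<1$. If $S$ is orthogonal to $1,v,|v|^2$ and $|S|\le\langle v\rangle^{-2}\omega^s$, then the solution of $\mathcal LG=S$ orthogonal to $1,v,|v|^2$ satisfies $|G|\le C_s\omega^s$, see \cite[Theorem 1.1]{JLT}.

\begin{lemma}\label{linear}
Let $\mathcal D=\dt+v_1\partial_x+\tilde E\partial_{v_1}$, where $\tilde E(t,x)$ is Lipschitz in $x$ and $|\tilde E|\le C_0$. Suppose that the scalar or vector valued function $G$ satisfies
\[
\mathcal DG-\eps^{-1}\mathcal LG=S,\qquad\|S\|_-\le C_0\|G\|_++h(t).
\]
Then $\mathcal N(G)\le C\{\eps^{-1/2}\|G(0)\|+\|h\|_{L^2(0,1)}\}$ for small $\eps$.
\end{lemma}

\begin{proof}
Write $G=\sqrt\omega\,G_1+G_2$, where $G_1(0)=0$, $G_2(0)=G(0)$ and
\begin{align*}
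\mathcal DG_1-\frac{\mathcal L(\sqrt\omega\,G_1)}{\eps\sqrt\omega}&=\frac{\mathbf 1_{|v|\le\Lambda}\mathcal KG_2}{\eps\sqrt\omega},\\
\mathcal DG_2+\frac1\eps(\nu-\mathbf 1_{|v|>\Lambda}\mathcal K)G_2&=S-(\mathcal D\sqrt\omega)\,G_1 .
\end{align*}
Fix $\Lambda$ large according to (a), and note that $|\mathcal D\sqrt\omega|\le C\langle v\rangle^3\sqrt\omega$. When $\mathcal D$ acts on the weight $\omega_M^{-1}$, it produces a term $C\|G_2\|_+^2$, which the damping absorbs. Thus
\begin{gather*}
\frac d{dt}\|G_1\|_{L^2}^2\le\frac C\eps\|G_2\|\,\|G_1\|_{L^2},\\
\frac d{dt}\|G_2\|^2+\frac c\eps\|G_2\|_+^2\le C\eps\{\|S\|_-^2+\|G_1\|_{L^2}^2\}.
\end{gather*}
Since $\|G\|_+\le C\|G_1\|_{L^2}+\|G_2\|_+$, the quantity $Y=\|G_1\|_{L^2}^2+\eps^{-1}\|G_2\|^2$ satisfies
\[
Y'+c\eps^{-2}\|G_2\|_+^2\le CY+Ch^2
\]
for small $\eps$. Gronwall's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hilbert}]
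\textbf{The expansion.} Let $F_a=\omega+\sum_{n=1}^5\eps^nF_n$ be the Hilbert expansion, constructed as in \cite[Section 2]{GJ}. The microscopic part of $F_n$ is found by inverting $\mathcal L$. Its macroscopic part solves a linear symmetric hyperbolic system coupled to the Poisson equation, and we give it zero initial data. Then $\iint F_n\,dxdv=0$. For any derivative $\partial$ in $t,x,v$,
\[
\mathcal L\partial G=\partial(\mathcal LG)-Q(\partial\omega,G)-Q(G,\partial\omega).
\]
Also $|Q(G_1,G_2)|\le C\langle v\rangle\omega^s$ when $|G_1|,|G_2|\le\omega^s$. So (c) and induction give
\begin{equation}\label{coef}
|\partial_{t,x,v}^\alpha F_n|\le C_{\alpha,s}\,\omega^s\qquad\text{for all $\alpha$ and all $\tfrac12\le s<1$.}
\end{equation}
Hence $F_a$ solves \eqref{vpb} up to a residual $\eps^5\mathcal R$ of zero total mass, with $\|\mathcal R\|+\|\nabla_{x,v}\mathcal R\|\le C$.

Let $0\le\psi\le1$ be smooth, equal to $1$ on $|v|\le1$ and to $0$ on $|v|\ge2$. We take
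\[
F^\eps(0)=c_\eps\Big\{\omega+\psi(v/R)\sum_{n=1}^5\eps^nF_n\Big\}(0),\qquad R^2=C_1|\log\eps|,
\]
where $c_\eps$ makes the mean density equal to $\bar\rho$. For $C_1$ large, \eqref{coef} with $s=\frac12$ shows that $F^\eps(0)-F_a(0)$ and its gradient are $O(\eps^6)$ in the norm $\|\cdot\|$. With $C_1$ fixed, \eqref{coef} with $s$ close to $1$ gives $\eps|F_n|\le C\sqrt\eps\,\omega$ on $|v|\le2R$. Thus $F^\eps(0)>0$.

\textbf{The remainder.} Let $E_a$ be the field of $F_a$. For $G$ of zero total mass, let $E[G]$ be the mean zero primitive of $\int G\,dv$. Then $F_a+G$ solves \eqref{vpb} if $G$ is a fixed point of the map $\tilde G\mapsto G$ defined by $G(0)=F^\eps(0)-F_a(0)$ and the linear equation
\begin{equation}\label{rem}
\mathcal DG-\frac{\mathcal LG}\eps=\frac{Q(F_a-\omega,G)+Q(G,F_a-\omega)}\eps-\sigma E[G]\partial_{v_1}F_a+\frac{Q(\tilde G,\tilde G)}\eps-\eps^5\mathcal R .
\end{equation}
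Here $\tilde E=\sigma(E_a+E[\tilde G])$. Suppose that $\tilde G$ has zero total mass and $\mathcal N(\tilde G)+\mathcal N(\nabla_{x,v}\tilde G)\le\eps^3$. Then $\tilde E$ and $\partial_x\tilde E$ are bounded. The first two terms on the right of \eqref{rem} are at most $C\|G\|_+$ in the norm $\|\cdot\|_-$. By (b) and Lemma \ref{linear}, $\mathcal N(G)\le C\eps^5$.

Now apply $\nabla_{x,v}$ to \eqref{rem}. The commutator with $\mathcal D$ is at most $C\|\nabla_{x,v}G\|$. The terms in which the derivative falls on $\omega$, $F_a$ or $E[G]$ are at most $C\eps^{-1}\|G\|_+$. Hence $\mathcal N(\nabla_{x,v}G)\le C\eps^4$, and the map preserves the set under consideration. For two inputs, the same lemma gives
\[
\mathcal N(G^{(1)}-G^{(2)})\le C\eps^2\mathcal N(\tilde G^{(1)}-\tilde G^{(2)}).
\]
So there is a fixed point, and $F^\eps=F_a+G$ satisfies the stated estimate.

\textbf{Positivity.} The collision frequency of $F=F^\eps$ is at least $c\langle v\rangle$, since $F-\omega$ is small in $L^\infty_xL^2(dv/\omega_M)$. With $F_-=\max(-F,0)$ we have
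\[
-Q^+(F,F)\le Q^+(F_-,|F|)+Q^+(|F|,F_-),\qquad|F|\le C\omega_M+|G| .
\]
Multiply \eqref{vpb} by $-F_-/\omega_M$, and use (a) for $\omega_M$ and (b) for $|G|$. The loss term absorbs all multiples of $\|F_-\|_+^2$ that arise, and we obtain
\[
\frac d{dt}\|F_-\|^2\le C_\eps\big\{1+\|G\|_+^2+\|\partial_xG\|_+^2\big\}\|F_-\|^2 .
\]
Therefore $F_-=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
We fix $n_0$ so large that the terms $o(1)$ above are small compared with $\delta$, and we let $N\to\infty$. Let $\omega_N$ be the Maxwellian on $[0,2]\times\T$ given by Proposition \ref{smooth}, and let $\bar\rho=\lim\bar\rho_N>0$.

\textbf{Step 1: the limit.} Consider an interval of fixed length in $y$ adjacent to either wall, with $y$ measured from that wall. On it, $a$ and $b$ do not depend on $N$ for large $N$. Since $k_i\to\infty$ with the level, \eqref{unif} bounds every time derivative there, uniformly in $N$. The equations then bound all the other derivatives. Along a subsequence, $(x,u,p)$ converges smoothly on each such interval, with $p>0$ and $x_y>0$ in the limit. We obtain two disjoint bodies of gas, attached to $x=0$ and to $x=2$. Let $\omega$ be their Maxwellian, extended by zero and reflected to $\T$.

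The cells of level at least $n$ are negligible as $n\to\infty$, uniformly in $N$. Indeed, the mass of $J_i$ is at most $Cm_i$. As $\rho\theta^{-3/2}=(a/b)^{5/2}$, its contribution to $\iint\omega_N|\log\omega_N|$ is at all times at most
\[
C\int_{J_i}a\,\{1+|\log(a/b)|\}\,dy\le Cm_i|\log\eta_i|=Cm_i^{1/20}.
\]
At $t=0$ its energy is at most $Cm_i$ for $i\ge3$, by Proposition \ref{transfer} and Lemma \ref{chain}. All these bounds are summable. Hence \emph{(i)} and \emph{(ii)} hold with $\omega_N$ in place of $F^\eps$. The energy bound comes from \eqref{energy}, and the entropy is constant because it is constant along particle paths.

\textbf{Step 2: location of the energy.} We may assume that $t_i$ and $t_{I-i}$ converge for each fixed $i$, that $t_{I/2}\to T$, and that $t_I\to T_1$. By \eqref{times}, $0<T<T_1<1$ and
\[
\lim_{i\to\infty}\lim_{N\to\infty}t_i=T=\lim_{i\to\infty}\lim_{N\to\infty}t_{I-i}.
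\]
Note that $X_j(-1)=o(1)$ for $j<i_*$, and $X_j(-1)=2-o(1)$ for $j\ge i_*$.

If $t\in[t_i,t_{i+1}]$, then \eqref{front} and Lemma \ref{chain} show that the gas in $i-\frac14\le y\le i+\frac54$ has energy at least $\frac12(1-\delta)$. For a fixed $t<T$, the index $i$ stays bounded as $N\to\infty$, and by \eqref{place} this gas lies in $x<\delta/2$. For a fixed $t\in(T,T_1)$, it is $I-i$ that stays bounded, and this gas lies in $x>2-\delta/2$. In both cases the convergence on these cells is smooth. Counting the reflected half of $\T$, we obtain \eqref{jump}. For $t<T$, \eqref{place} also shows that the two bodies lie in $|x|<\delta$ and $|x-2|<\delta$.

\textbf{Step 3: the kinetic solutions.} The system \eqref{ep} is invariant under
\[
(\rho,u,\theta,E,\bar\rho)\mapsto(\kappa^2\rho,\kappa u,\kappa^2\theta,\kappa^2E,\kappa^2\bar\rho),
\]
with the new functions evaluated at $(\kappa t,x)$. Taking $\kappa^2=\bar\rho/\bar\rho_N\to1$, we may assume that every $\omega_N$ has background $\bar\rho$. This does not affect the convergence on $[0,1]$.

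For each $N$, Proposition \ref{hilbert} gives solutions $F^{\eps,N}\ge0$ that tend to $\omega_N$ as $\eps\to0$, uniformly in time, in a Gaussian weighted $L^2$ space. For $z,z'\ge0$ we have
\[
|z\log z-z'\log z'|\le C|z-z'|^{1/2}+C|z-z'|(z+z').
\]
Hence there are $\eps_N\downarrow0$ such that, for $\eps\le\eps_N$,
\[
\sup_{0\le t\le1}\iint\big\{(1+|v|^2)|F^{\eps,N}-\omega_N|+|F^{\eps,N}\log F^{\eps,N}-\omega_N\log\omega_N|\big\}dxdv\le\frac1N .
\]
Put $F^\eps=F^{\eps,N}$, where $N$ is the largest member of the subsequence with $\eps\le\eps_N$. This proves \emph{(i)} and \emph{(ii)}.

\textbf{Step 4: failure of the energy equation.} Let $0\le\varphi\le1$ be smooth on $\T$, equal to $1$ on $|x|<\delta$ and to $0$ on $|x-2|<\delta$. By Fatou's lemma, $\int e\,dx\le1+\delta$. So \eqref{jump} gives
\[
\int\varphi e\,dx\ge1-\delta\quad(t<T),\qquad\int\varphi e\,dx\le2\delta\quad(T<t<T_1).
\]
If $e_t+q_x=s$ with $q$ and $s$ locally integrable, then $\int\varphi e\,dx$ agrees almost everywhere with a continuous function of $t$. This is impossible, because $1-\delta>2\delta$.
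\end{proof}

\end{document}
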